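\documentclass[11pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{fullpage}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator*{\Res}{Res}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\cub}[1]{\langle #1\rangle}
\def\Q{{\mathbf Q}}
\def\Z{{\mathbf Z}}
\def\A{{\mathbf A}}
\def\C{{\mathbf C}}
\def\cO{{\mathcal O}}
\def\Qr{{\mathbf Q}^{\mathrm{rad}}}

\begin{document}
\title{On the algebraicity of the Fourier coefficients of the sextic theta function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
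The theta functions on the six-fold cover of $\SL_2$ do not have a unique Whittaker model, and the Hecke operators leave their Fourier coefficients at primes undetermined. We prove that, over any number field containing the sixth roots of unity, all of their coefficients are algebraic multiples of a single constant. The proof evaluates in two ways a double pole of an exterior square integral on a cover of $\GL_4$.
\end{abstract}

\maketitle

\section{Introduction}
Kubota's theta functions of order $n$ \cite{kub} are residues of Eisenstein series on the $n$-fold cover of $\SL_2$. Their Fourier coefficients $\tau(r)$ are residues of Dirichlet series of Gauss sums. Patterson \cite{pat} evaluated these when $n=3$, and Kazhdan and Patterson \cite{kp} explained his result by the uniqueness of a Whittaker model, which fails for $n\ge4$. When $n=6$ and $\pi$ is prime, the Hecke operators determine neither $\tau(\pi)$ nor $\tau(\pi^2)$. Wellhausen \cite{wel} computed the sextic coefficients numerically over $\Q(\sqrt{-3})$. Chinta, Friedberg and Hoffstein \cite{cfh} conjectured a formula at square indices, and Friedberg and Ginzburg \cite{fg} constructed automorphic forms whose coefficients obey that formula at suitable primes. Br\"oker and Hoffstein \cite{bh} extended the computations and conjectured values for $\tau(\pi)^2$. This work points to algebraic values, but as far as we know the algebraicity of $\tau(\pi)/\tau(1)$ has remained unproved.

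We prove it here, for every index and over every number field $F$ containing the sixth roots of unity. Let $g_6(r,c)$ be the sextic Gauss sum over a ring $\cO_S$ of $S$-integers, and let $\Psi$ be a function with algebraic values on $F_S^\times/F_S^{\times6}$. We show that there is a number $\Omega\in\C^\times$, independent of $r$, $S$ and $\Psi$, such that
\[\Res_{s=2/3}\ \sum_{c\in\cO_S/\cO_S^{\times6}}g_6(r,c)\Psi(c)\,Nc^{-s-1/2}\ \in\ \Omega\,\ol{\Q}.\]
More precisely, these series split into pieces indexed by the square classes $m$ of $F$. The residue of each piece, divided by $\Omega$, has its fourth power in the field generated by the values of $\Psi$ and the radicals of rational numbers. See Theorem \ref{main} and Corollary \ref{classical}. We do not obtain the exact values conjectured in \cite{bh}.

Let $\rho$ be a residue belonging to the class $m$. We prove two relations. The first says that $\rho\ol\rho$ is algebraic up to a constant. It comes from restricting a cubic theta function over $F(\sqrt m)$ to $\SL_2$ over $F$. The second says that $\rho^2/\ol\rho^{\,2}$ is algebraic up to a constant, and this is the main point. We apply the exterior square integral of Jacquet and Shalika \cite{js} to a sextic theta function on $\GL_4$. The integral has a double pole. Its leading coefficient is given by the constant term along $\GL_2\times\GL_2$, and so by a product of two theta coefficients. On the other hand, for suitable data the unfolded integral is the square of a Dirichlet series formed with the \emph{conjugate} Gauss sums.

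Several earlier ideas enter. The integrals are regularized by Zagier's method \cite{zag}. Patterson \cite{pat2} was led to his conjecture for $n=4$ by comparing a convolution with a double pole to the square of a series of Gauss sums. We obtain the coefficients on $\GL_4$ from those on $\GL_5$, where the Whittaker model is unique; this step is an instance of the duality predicted by Bump and Hoffstein \cite{buho}. Proposition \ref{cubic}(2) is a form of the relation conjectured in \cite{cfh}. Finally, as in the work of Piatetski-Shapiro and Rallis \cite{psr}, we compensate for the lack of uniqueness by proving each local identity for all functionals at once.

Section \ref{sec:global} introduces the Dirichlet series, theta functions and integrals. Section \ref{sec:main} unfolds the integrals and deduces the main theorem from local statements, which are proved in Sections \ref{sec:unram} and \ref{sec:ram}. Section \ref{sec:classical} treats the classical coefficients, and the appendix contains the regularization.

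\section{Global constructions}\label{sec:global}
Let $F\supseteq\mu_6$ be a number field; its infinite places are complex. Fix an embedding $\mu_6\subset\C^\times$ and a nontrivial character $\psi$ of $F\backslash\A$. Let $\Qr\subset\ol\Q$ be generated by all roots of the polynomials $X^N-a$ with $a\in\Q$. This field contains the roots of unity and is stable under complex conjugation. A \emph{constant} is a complex number depending only on $F$ and on data fixed once and for all. It never depends on the square class $m$, the set $S$, or the vectors chosen in terms of them. At a finite place, $\cO_p$ and $\cO_p^\times$ have volume one.

\subsection{Gauss sums and Dirichlet series}
Write $(x,y)$ for the sextic Hilbert symbol, and put $\cub{x,y}=(x,y)^2$ and $\chi_m(x)=(m,x)^3$. Let $\gamma(x)$ be the Weil index of $\psi(xt^2)$ divided by that of $\psi(t^2)$ \cite{weil}. It depends only on the square class of $x$, it satisfies $\gamma(x)\gamma(y)=(x,y)^3\gamma(xy)$, and its product over all places is $1$ on $F^\times$.

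We let $S$ denote a finite set of finite places, containing those above $6$ and those where $\psi$ is ramified, such that $\cO_S$ is principal. We enlarge it freely, and put $F_S=\prod_{v\in S}F_v$. For $p\notin S$, let $\varpi$ be a uniformizer and $q$ the order of the residue field. If $c\in F_p^\times$ has order $1$, set
\[G_j(c)=q^{-1/2}\sum_{y\in(\cO_p/\varpi)^\times}\psi(y/c)(c,y)^j.\]
Put $G_j(c)=1$ if $c$ is a unit, and $G_j(c)=0$ for all other $c$. We write $g=\ol{G_2}=G_4$ and $\epsilon=(\varpi,\varpi)=(\varpi,-1)$. Then $G_3(\varpi)=\gamma(\varpi)$, $\gamma(\varpi)^2=\epsilon$ and $G_5(\varpi)=\epsilon\,\ol{G_1(\varpi)}$. The Hasse-Davenport product formula gives
\begin{equation}\label{HD}G_1(c)=\gamma(c)\cub{2,c}G_2(c)^2.\end{equation}
For nonzero $c\in\cO_S$, the symbols $G_j(c)$, $g(c)$ and $\chi_m(c)$ denote products over $p\notin S$, and $Nc=\#\cO_S/c$.

For a function $\Psi$ on $F_S^\times/F_S^{\times6}$, Kubota's series is
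\[D(s,\Psi)=\sum_{c\in\cO_S/\cO_S^{\times6}}G_1(c)\Psi(c)Nc^{-s}.\]
It is meromorphic, with at most a simple pole at $s=2/3$ \cite{kub,kp}. Given $m\in\cO_S^\times$, we say that $\Psi$ has \emph{class $m$} if $\Psi/(\gamma\chi_m)$ is invariant under $F_S^{\times3}$.

Every $D(s,\Psi)$ is a finite sum of series having a class. To see this, decompose $\Psi/\gamma$ according to the quadratic characters of $F_S^\times$. By (\ref{HD}), a character that is nontrivial on $\cO_S^\times$ contributes zero, and by class field theory the others are the $\chi_m$. Also by (\ref{HD}), the series of class $m$ are, up to rational factors, obtained by conjugating the coefficients of the series
\[D_m(s,\Psi)=\sum_{c\in\cO_S/\cO_S^{\times3}}\chi_m(c)g(c)^2\Psi(c)Nc^{-s},\qquad \Psi:F_S^\times/F_S^{\times3}\to\C.\]
Let $V_m\subset\C$ be the $\Qr$-span of the residues of $D_m(s,\Psi)$ at $s=2/3$, for all $S$ and all $\Qr$-valued $\Psi$.

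These series will arise in the following form. For a function $f$ on $\A_f^\times$ put
\[Z(f,w)=\sum_{d\in F^\times/F^{\times3}}\int_{\A_f^\times}f(dx^3)|dx^3|^w\,d^\times x.\]
Let $\kappa_p(d)=|d|^{1/3}g(d)^2$, and suppose $f=f_S\otimes\bigotimes_{p\notin S}\chi_m\kappa_p$ with $f_S\in C_c^\infty(F_S^\times)$. Then $Z(f,w)=D_m(w+\frac13,\Psi_w)$, where $\Psi_w(d)=\int f_S(dx^3)|dx^3|^wd^\times x$. Denote the residue at $w=1/3$ by $R_m(f_S)$. Every $\Qr$-valued $\Psi$ equals $\Psi_{1/3}$ for some $\Qr$-valued $f_S$, so the corresponding numbers $R_m(f_S)$ span $V_m$. A residue that occurs for $S$ also occurs for every larger set.

\subsection{Covering groups}
Let $n=3$ or $6$, and let $\{x,y\}=(x,y)^{6/n}$. Matsumoto's $n$-fold cover of $\SL_n$ is generated by the root elements $x_{ij}(u)$. With $w_{ij}(y)=x_{ij}(y)x_{ji}(-1/y)x_{ij}(y)$ and $h_{ij}(y)=w_{ij}(y)w_{ij}(-1)$, one has \cite[\S9]{mil}
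\[h_{ij}(x)h_{ij}(y)=\{x,y\}h_{ij}(xy),\qquad t\,h_{ij}(y)\,t^{-1}=\{t_i/t_j,y\}h_{ij}(y),\qquad h_{ik}(y)=h_{jk}(y)h_{ij}(y)\]
for diagonal $t$. In $\SL_2$ we write $x(u)$, $h(y)$ and $w_0=w_{12}(1)$, so that
\begin{equation}\label{bruhat}w_0\,x(-y)=h(y)^{-1}x(y)x_{21}(-1/y).\end{equation}

We cover $\GL_{n-1}$ by embedding it in $\SL_n$ as $\diag(A,\det A^{-1})$. Put $e_i=h_{in}$, $t(x_1,\dots,x_{n-1})=e_1(x_1)\cdots e_{n-1}(x_{n-1})$ and $z(x)=t(x,\dots,x)$. The element $z(x)$ is central. For $i\ne j$ we have $e_i(x)e_j(y)=\{x,y\}e_j(y)e_i(x)$ and $h_{ij}=e_j^{-1}e_i$, whence
\begin{equation}\label{th}t(x_1,\dots,x_{n-1})\,h_{i,i+1}(y)=\{x_i,y\}\,t(\dots,x_iy,x_{i+1}/y,\dots).\end{equation}
The elements $t(x_1^n,\dots,x_{n-1}^n)$ form a group $T^n$, which is central in the cover of the torus and stable under the Weyl group. We write $\delta$ for the modulus character of the Borel subgroup of $\GL_{n-1}$, and $\delta_n=\delta^{(n-1)/2n}$. For $n=3$ we put $a(d)=e_1(d)$. For $n=6$ we put $b(c)=e_2(c)e_3(c)$, so that $b(c)b(c')=(c,c')^3b(cc')$.

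\subsection{Theta functions}
Let $\Theta^{(3)}$ and $\Theta^{(6)}$ be the residual theta representations of these covers of $\GL_2$ and $\GL_5$. We normalize them so that $T^n$ acts on the left of the constant term along the Borel subgroup by $\delta_n$, and so that $z(x)$ acts by $1$ if $n=3$ and by $\gamma(x)$ if $n=6$. We use the following results of \cite[\S\S I.2, I.6, II.1, II.2]{kp}; see also \cite{cai}.
\begin{enumerate}
\item[(T1)] The constant term embeds $\Theta=\Theta_\infty\otimes\Theta_f$ in a principal series, as the image of the long intertwining operator. Here $\Theta_\infty$ is an irreducible principal series. Each $\Theta_p$ is irreducible, with irreducible Jacquet module.
\item[(T2)] The global Whittaker functional $W$ is nonzero on $\Theta$.
\item[(T3)] On the derived group of a Levi subgroup, the corresponding constant term of an element of $\Theta$ is again a residual theta function.
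\end{enumerate}

Call $v\in\Theta_f$ \emph{rational} if its constant term, a function on the finite adelic group, takes values in $\Qr$. The normalized local intertwining operators are defined over $\Qr$, so the rational vectors form a $\Qr$-structure. Whittaker functionals on Archimedean principal series are unique. Thus $W=W_\infty\otimes W_f$, and the same holds for Whittaker coefficients of constant terms. For each $n$ fix a rational $v_0$ with $W_f(v_0)\neq0$. We always assume that $v_0$ is the spherical vector $v^\circ$ outside $S$.

For $n=3$ the Archimedean vector will always be spherical. If $\psi_v(x)=e^{2\pi i\tr(\lambda x)}$, we normalize its Whittaker function at $a(y)$ to be $|\lambda y|^{1/2}K_{1/3}(4\pi|\lambda y|^{1/2})$, where $|y|=y\ol y$.

Let $\Sigma$ be the space of smooth genuine functions on the cover of $a(\A_f^\times)$ that are left invariant under $a(F^\times)$ and under cubes. Let $\sigma(d)$ be right translation by $a(d)$, and let $\ell$ be evaluation at $1$. Then $\Sigma=\bigotimes\Sigma_v$ with each $\Sigma_v$ irreducible \cite[\S II.1]{kp}. We view vectors of $\Theta^{(3)}_f$ as $\Sigma$-valued functions with $v(a(d)\,\cdot)=|d|^{1/3}\sigma(d)v(\cdot)$. For $p\notin S$, let $\xi_0\in\Sigma_p$ be the spherical vector and put $\xi_j=\sigma(\varpi^j)\xi_0$, which depends only on $j$ modulo $3$. Define the Jacquet integral $J(v)=\int v(w_0x(u))\psi(-u)\,du$, and let $\omega_S\in\Sigma_S$ and $\omega_p\in\Sigma_p$ be its values on the components of $v_0$. Modulo $T^3$ and the center we have $h_{12}(y)^{-1}=a(y)$, so (\ref{bruhat}) gives
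\begin{equation}\label{omega}\omega_p=\xi_0+q^{-1/6}\,\ol{g(\varpi)}\,\xi_{-1}.\end{equation}
For $f\in C_c^\infty(F_S^\times)$ put
\[B_S(f)=\prod_{v\in S}(1+q_v^{-1})^{-1}\int_{F_S^\times}f(d)|d|^{1/3}\,\sigma(d)\omega_S\otimes\sigma(d)\omega_S\,d^\times d\ \in\ \Sigma_S\otimes\Sigma_S,\]
and define $B_p$ in the same way.

A \emph{sextic theta function} on $\SL_2$ is a residue at $\nu=1/6$ of an Eisenstein series whose section satisfies $f(h(x^6)\,\cdot)=|x|^{6+6\nu}f(\cdot)$. It has \emph{class $m$} if $h(x^3)$ acts on the left of its constant term by $\gamma(x)\chi_m(x)|x|^{5/2}$. Rational vectors are defined as above.

\begin{lemma}\label{sextic}
There is a constant $C$ such that $W_f(v)\in C\,\ol{V_m}$ for every rational sextic theta vector $v$ of class $m$.
\end{lemma}
\begin{proof}
Up to a constant, $v$ is the residue attached to a rational section $f$ whose unitary character on the $h(x^3)$ is also $\gamma\chi_m$. Take $S$ large. By (\ref{bruhat}), the Jacquet integral at $p\notin S$ acts on the spherical vector of the inducing representation as $1+q^{-1/2-\nu}G_1(\varpi)h(\varpi^{-1})^{-1}$. Expand the product over $p$, and use the invariance under $h(c^{-1})$ for $c\in\cO_S$. The result is a rational multiple of $D(\frac12+\nu,\Psi)$, where $\Psi(c)$ is the value at $h(c^{-1})$ of the Jacquet integral of $f_S$. That integral is a finite sum, so $\Psi$ is $\Qr$-valued at $\nu=1/6$. Finally $\Psi(cx^3)=(c,x)^3\gamma(x)\chi_m(x)\Psi(c)$, which says that $\Psi$ has class $m$.
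\end{proof}

\subsection{The global integrals}\label{subsec:int}
Let $H$ be the semidirect product of a cubic cover of $\SL_2(\A)$ with $\A^\times$, where $[x]\in\A^\times$ acts as conjugation by $\diag(x^3,1)$. Let $\Phi$ be a smooth genuine function on $H$ that is left invariant under the rational points, finite under a maximal compact subgroup, and of uniform moderate growth. We call $\Phi$ \emph{admissible} if it is invariant under the central elements $h(x^3)[x^{-2}]$ and its constant term is $\Phi^0+\Phi^1$, where
\begin{itemize}
\item $\Phi^1([x]\,\cdot)$ decreases rapidly as $|x|\to\infty$, uniformly on compact sets, and
\item $\Phi^0$ is a finite sum of functions $\Phi^0_\chi$, indexed by Hecke characters with $\chi^2=1$, such that $\Phi^0_\chi([x]\,\cdot)=\chi(x)|x|^2\Phi^0_\chi(\cdot)$.
\end{itemize}
For such $\Phi$ we set $Z(\Phi,w)=\int_{F^\times\backslash\A^\times}\Phi^1([x])|x|^{3w-2}\,d^\times x$.

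In $\GL_5$, let $\ol U$ be generated by the $x_{i1}$ with $2\le i\le5$, and let $N'$ be generated by the $x_{ij}$ with $2\le i<j\le5$. For $\phi\in\Theta^{(6)}$ define, with probability measures,
\[\phi^\flat(\cdot)=\int_{F^\times\backslash\A^1}\int_{\ol U(F)\backslash\ol U(\A)}\phi(u\,e_1(x^3)\,\cdot)\,\gamma(x)\,du\,dx.\]
This function is left invariant under $b(F^\times)$ and under the group $\SL_4(F)$ on the last four coordinates. Moreover
\begin{equation}\label{flat}\phi^\flat(e_1(x^3)\,\cdot)=\gamma(x)^{-1}|x|^{-5}\phi^\flat(\cdot)\qquad(x\in\A^\times).\end{equation}
Let $\Lambda(\phi)$ be the $\psi$-Whittaker coefficient of $\phi^\flat$ along $N'$, and write $\Lambda=\Lambda_\infty\otimes\Lambda_f$. Our main integral, which converges for $\mathrm{Re}(w)$ large, is
\[I_m(\phi,w)=\int_{\A^\times}\int_\A\gamma(c)^{-1}\chi_m(c)\,\Lambda\big(b(c)x_{43}(y)\phi\big)\,|c|^{w-5/2}\,dy\,d^\times c.\]

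\section{Main theorems}\label{sec:main}
We first find the poles of the global integrals. We then state the local results and combine them.

\subsection{Unfolding}
Let $M^*$ be the product of the local intertwining operators $f\mapsto\int f(w_0x(u)\,\cdot)\,du$, each multiplied by $(1+q^{-1})^{-1}$ at a finite place. The next two statements are proved in Appendix \ref{app}.

\begin{proposition}\label{zagier}
If $\Phi$ is admissible, then $Z(\Phi,w)$ is meromorphic and
\[\lim_{w\to1/3}(w-\tfrac13)^2Z(\Phi,w)=C_0\,(M^*\Phi^0_1)(1)\]
for a constant $C_0\ne0$.
\end{proposition}

\begin{proposition}\label{norm}
There is an absolute constant $c_0\neq0$ with the following property. For every number field $E\supseteq\mu_3$, every additive character, and every rational cubic theta vector $v$ over $E$, we have $|W_f(v)|^2\in c_0^{[E:\Q]}\Qr$.
\end{proposition}

\begin{proposition}\label{cubic}
There are nonzero constants $C_1$ and $C_2$ such that
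\begin{enumerate}
\item $V_m\ol{V_m}\subseteq C_1\Qr$ for all $m$, and
\item $R_1(f)=C_2\,(\ell\otimes\ell)\big(B_S(f)\otimes\bigotimes_{p\notin S}(\xi_0\otimes\xi_0)\big)$ for all $S$ and all $f\in C_c^\infty(F_S^\times)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $E=F[X]/(X^2-m)$, which is $F\times F$ when $m=1$. Use the additive character $\psi(\tr(\sqrt m\,x))$ of $E$. Choose a rational cubic theta vector $v_E$ over $E$ with $x_E=W_f(v_E)\neq0$, and take $S$ so large that $m\in\cO_S^\times$ and $v_E$ is spherical outside $S$.

Restrict a theta function $\theta$ over $E$ to $H$, sending $[x]$ to $a(x^3)$. The restriction $\Phi$ is admissible. Indeed, $\Phi^0=\Phi^0_1$ is the constant term of $\theta$, and
\[\Phi^1([x])=\sum_{d\in F^\times}W(a(dx^3)\theta),\]
because $\tr(\sqrt m\,d)=0$ exactly when $d\in F$.

Let $p\notin S$. By the Hasse-Davenport lifting formula, the normalized cubic Gauss sum of $\varpi$ over $E_p$ is $\cub{\varpi,m}^{-1}\chi_m(\varpi)G_2(\varpi)^2$. Thus (\ref{tau}) below shows that the spherical Whittaker function at $a(d)$, for $d\in F_p^\times$, is $|d|^{2/3}\cub{d,m}\sum_{i\ge0}(\chi_m\kappa_p)(d\varpi^{-3i})$. By Lemma \ref{kirillov}, given $f_S$ we can choose the vector at $S$ so that its Whittaker function is $x_E|d|^{2/3}\cub{d,m}f_S(d)$. This vector is rational if $f_S$ is $\Qr$-valued. The symbols $\cub{d,m}$ cancel by reciprocity, and we get
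\begin{equation}\label{asai}Z(\Phi,w)=\tfrac13\,x_E\,Z_\infty(w)\,\zeta^S(3w)\,Z\Big(f_S\otimes\bigotimes_{p\notin S}\chi_m\kappa_p,\,w\Big).\end{equation}
Here $Z_\infty$ is a product of Mellin transforms of $K_{1/3}^2$. It converges for $\mathrm{Re}(w)>0$, and $Z_\infty(1/3)$ is a positive constant times a rational power of $N_{F/\Q}(m)$.

If $\theta$ is rational, then $(M^*\Phi^0)(1)$ lies in $\Qr$ up to a constant. Comparing double poles in (\ref{asai}) gives $x_EV_m\subseteq C\Qr$ for a constant $C$. Now (1) follows from Proposition \ref{norm}, applied to each factor when $m=1$.

For (2) take $m=1$ and $v_E=v_0\otimes a(-1)v_0$. At $S$ we use $v_1\otimes a(-1)v_2$, where $a(d)v_i\equiv|d|^{1/3}f_i(d)v_0$ in the twisted Jacquet module, with $f_1=f$ and with $f_2=1$ on the support of $f$. The function $u\mapsto v_i(w_0x(u))$ is $O(|u|^{-2/3})$ in each variable, so it is square integrable. Its Fourier transform at $d$ is
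\[|d|^{-2/3}\sigma(d)J(a(d)v_i)=|d|^{-1/3}f_i(d)\,\sigma(d)\omega_S.\]
By Plancherel's formula, the component at $S$ of $(M^*\Phi^0)(1)$ is a nonzero constant times $\prod_{v\in S}(1-q_v^{-1})B_S(f)$. The other finite components are $\xi_0\otimes\xi_0$, and the Archimedean one is nonzero. The factor $\prod(1-q_v^{-1})$ also occurs in the residue of $\zeta^S(3w)$, so it cancels in (\ref{asai}).
\end{proof}

Next we express $\Lambda$ in terms of $W$. Put $u(y)=x_{13}(y_3)x_{14}(y_4)x_{15}(y_5)$. For $v\in\Theta_f^{(6)}$ and $d\in\A_f^\times$, put $f_v(d)=\gamma(d)\cub{2,d}|d|^{-5/3}W_f(e_1(d)v)$.

\begin{proposition}\label{descend}
There is a constant $C_3$ such that, for all $v\in\Theta^{(6)}_f$,
\[\Res_{w=1/3}Z(f_v,w)=C_3\int_{\A_f^3}\Lambda_f(u(y)v)\,dy.\]
\end{proposition}
\begin{proof}
Fix a smooth vector $v_\infty$ such that $W_\infty(e_1(d)v_\infty)$ is nonnegative, nonzero and compactly supported in $d$. One obtains it by convolving along $x_{12}$ with a Schwartz function. Let $\phi=v_\infty\otimes v$. By the product formulas for $\gamma$ and the Hilbert symbol,
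\begin{equation}\label{mellin}\int_{F^\times\backslash\A^\times}\sum_{d\in F^\times}W(e_1(d)e_1(x^3)\phi)\,\gamma(x)|x|^{3w-5}\,d^\times x\end{equation}
equals $Z(f_v,w)$ times a fixed entire function that is nonzero at $1/3$.

Let $\Xi$ be the Fourier coefficient of $\phi$ along the group generated by $N'$ and the $u(y)$, for the character $\psi(n_{23}+n_{34}+n_{45})$. Expanding along $x_{12}$ shows that the sum in (\ref{mellin}) is $\Xi(e_1(x^3))$ minus a term that is homogeneous of degree $5$ in $|x|$. The range $|x|\ge1$ contributes an entire function. On $|x|\le1$ the homogeneous term contributes a pole at $w=0$ only.

To treat $\Xi$ on $|x|\le1$, we exchange $x_{13},x_{14},x_{15}$ in turn for $x_{21},x_{31},x_{41}$; see \cite[Lemma 7.1]{grs} and \cite[\S2.2]{fg}. This does not require cuspidality. If $\Xi'$ is the coefficient along $N'$ and these three root groups, then
\[\Xi(e_1(x^3))=\int_{\A^3}\Xi'(u(y)e_1(x^3))\,dy=|x|^9\int_{\A^3}\Xi'(e_1(x^3)u(y))\,dy.\]
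The integrand is a Schwartz function of $y$, with seminorms bounded polynomially in $|x|^{-1}$. Now expand $\Xi'$ along $x_{51}$. The nonconstant terms are Whittaker functions, and their sum decreases rapidly as $|x|\to0$. By (\ref{flat}), the constant term contributes a constant times
\[\int_0^1t^{3w-1}\,\frac{dt}{t}\cdot\int_{\A^3}\Lambda(u(y)\phi)\,dy\]
to (\ref{mellin}). Taking the residue at $w=1/3$ proves the proposition.
\end{proof}

Write $\ol{V_m}{}^2$ for the span of the products of two elements of $\ol{V_m}$.

\begin{proposition}\label{exterior}
Fix $v_\infty\in\Theta^{(6)}_\infty$ finite under the maximal compact subgroup. There is a constant $C_4$ such that, for every $m$ and every rational $v$, the function $I_m(v_\infty\otimes v,w)$ is meromorphic and
\[\lim_{w\to1/3}(w-\tfrac13)^2I_m(v_\infty\otimes v,w)\in C_4\,\ol{V_m}{}^2.\]
\end{proposition}
\begin{proof}
Let $\phi=v_\infty\otimes v$. Embed $\SL_2$ diagonally on the coordinates $(2,4)$ and $(3,5)$. Then $h(y)=h_{24}(y)h_{35}(y)$, and the induced cover is cubic. Let $U$ be generated by $x_{23},x_{25},x_{43},x_{45}$. For $k$ in the cover of $\SL_2(\A)$, consider the Shalika coefficient
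\[\Phi(k[x])=\gamma(x)^{-1}\chi_m(x)|x|^{-5/2}\int_{U(F)\backslash U(\A)}\phi^\flat(u\,k\,b(x^3))\,\psi(-u_{23}-u_{45})\,du.\]

We check that $\Phi$ is admissible. Let $y=x^3$ and $\eta=(y,y)=\gamma(x)^2$. The $e_i(y)$ commute with each other up to $\eta$, and $e_i(y)^2=\eta\,e_i(y^2)$. Hence
\[h(y)b(y^{-2})=e_4(y)^{-1}e_2(y)e_5(y)^{-1}e_3(y)b(y^{-2})=\eta\,e_1(y)^{-1}e_1(y^2)z(y)z(y^{-2}).\]
By (\ref{flat}) this acts on $\phi^\flat$ by $\eta\gamma(x)^2|x|^{-5}=|x|^{-5}$. So $\Phi$ is invariant under $h(x^3)[x^{-2}]$.

In the constant term of $\Phi$, exchange $x_{43}$ for $x_{24}$ and then expand along $x_{34}$, as in \cite{js}. At $k$ the result is
\[\int_\A\Lambda^0(x_{43}(y')k\phi)\,dy'+\sum_{c\in F^\times}\int_\A\Lambda(b(c)x_{43}(y')k\phi)\,dy',\]
where $\Lambda^0$ is the coefficient of $\phi^\flat$ along $N'$ for the character $\psi(n_{23}+n_{45})$. We take the two terms to be $\Phi^0$ and $\Phi^1$. The second has the required decay by the usual estimates for Whittaker functions.

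The coefficient $\Lambda^0$ factors through the constant term $\phi'$ of $\phi^\flat$ along the parabolic subgroup with blocks $(2,3)$ and $(4,5)$. Under left translation by $b(x^3)$, the function $\phi'$ is a finite sum of eigenfunctions $\phi'_{m'}$ with characters $\gamma\chi_{m'}|\cdot|^{15/2}$. Moving $b(x^3)$ past $x_{43}(y')$ costs a factor $|x|^{-3}$. So $\phi'_{m'}$ contributes $\Phi^0_\chi$ with $\chi=\chi_{mm'}$, and $\Phi$ is admissible.

In particular $\Phi^0_1$ comes from $\phi'_m$. We find its class, omitting powers of $|x|$. Since $z(y)=e_1(y)b(y)e_4(y)e_5(y)$, the element $e_4(y)e_5(y)$ acts on $\phi'_m$ by $\gamma^2(\gamma\chi_m)^{-1}=\gamma\chi_m$, just as $b(y)$ does. By (\ref{th}),
\[b(y)h_{23}(y)=\eta\,e_2(y^2),\qquad e_4(y)e_5(y)h_{45}(y)=\eta\,e_4(y^2).\]
Therefore both $h_{23}(y)$ and $h_{45}(y)$ act by $\gamma\chi_m$ on the constant term of $\phi'_m$ along the Borel subgroup. By (T3), the restriction of $\phi'_m$ to $\SL_2\times\SL_2$ is a sum of products of two sextic theta functions of class $m$. These may be taken rational, since all the projections we have made are finite averages.

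By Lemma \ref{sextic}, the finite part of this component of $\Lambda^0$ takes values in $C^2\,\ol{V_m}{}^2$ on rational vectors. Its Archimedean part does not depend on $m$. At the finite places the integral over $y'$ is a finite sum, and $M^*$ is defined over $\Qr$. Proposition \ref{zagier} now gives the assertion with $Z(\Phi,w)$ in place of $I_m(\phi,w)$.

Finally, write $I_m(\phi,w)=\int_{\A^\times}f(c)|c|^wd^\times c$. Then $\Phi^1([x])=|x|^2\sum_{c\in F^\times}f(cx^3)$. The function $f$ is invariant under an open compact subgroup of $\A_f^\times$, which together with $F^\times\A^{\times3}$ generates a subgroup of finite index in $\A^\times$. Choose coset representatives $c_j\in\A_f^\times$. Then $I_m(\phi,w)$ is a $\Qr$-linear combination of the functions $|c_j|^wZ(\Phi_j,w)$, where $\Phi_j$ is attached to the rational vector $b(c_j)v$.
\end{proof}

\subsection{Non-unique models}
The functional $\Lambda_f$ is not a product of local functionals. We therefore state the local results for arbitrary functionals. A functional on a local component of $\Theta^{(6)}$ is \emph{of type $\Lambda$} if it is invariant under $\ol U$ and transforms under $N'$ by $\psi(n_{23}+n_{34}+n_{45})$. Put
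\[\Delta(d,c)=\gamma(d)^{-1}\gamma(c)\cub{2,d}^{-1}|d|^{5/3}|c|^{5/6}.\]

\begin{theorem}\label{unram}
Let $p\notin S$, let $c\in F_p^\times$, and let $k=\ord(c)$.
\begin{enumerate}
\item There are $f_0,f_1,f_2\in C_c^\infty(F_p^\times)$ such that, if $0\le k\le2$, every Whittaker functional $L$ on $\Theta_p^{(6)}$ satisfies
\[L(e_1(d)b(c)v^\circ)=L(v^\circ)\,\Delta(d,c)\sum_{i\ge0}f_k(d\varpi^{-6i}).\]
Moreover
\begin{equation}\label{square}\sum_{k=0}^2B_p(f_k)X^k=\big(\xi_0+q^{-1}g(\varpi)^2X\,\xi_1\big)^{\otimes2}.\end{equation}
\item Let $L$ be of type $\Lambda$. Then $|c|^{-5/2}L(b(c)v^\circ)$ vanishes unless $k\ge0$ and $k\equiv0,1,2\pmod6$. For $k\geq0$ it is unchanged when $c$ is multiplied by $\varpi^6$. Furthermore, $L(b(c)v^\circ)$ equals $\int L(b(c)x_{43}(y)v^\circ)\,dy$ for all $k$, and it equals $\int L(b(c)u(y)v^\circ)\,dy$ if $0\le k\le2$.
\end{enumerate}
\end{theorem}

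For $\xi\in\Sigma_S$, expanding the product and using the invariance of $\ell$ under $F^\times$ gives
\begin{align}\label{Lxi}
\mathcal D_m(s,\xi)&:=\ell\Big(\xi\otimes\bigotimes_{p\notin S}\big(\xi_0+\chi_m(\varpi)g(\varpi)^2q^{-s}\xi_1\big)\Big)\\
&\ =\sum_{c\in\cO_S/\cO_S^\times}\chi_m(c)g(c)^2\,\ell\Big(\sigma(c)^{-1}\xi\otimes\bigotimes_{p\notin S}\xi_0\Big)Nc^{-s}.\nonumber
\end{align}
This is one of the series $D_m(s,\Psi)$.

\begin{proposition}\label{ram}
Suppose $V_m\neq0$. For $S$ large there are $\xi\in\Sigma_S$, $\beta\in C_c^\infty(F_S^\times)$ and rational vectors $v_S,v_S'\in\Theta_S^{(6)}$ with the following properties.
\begin{enumerate}
\item The residue of $\mathcal D_m(s,\xi)$ at $s=2/3$ is a nonzero element of $V_m$, and $B_S(\beta)=\xi\otimes\xi$.
\item For every Whittaker functional $L$, we have $L(e_1(d)b(c)v_S)=L(v_0)\Delta(d,c)\beta(d)\chi_m(c)\mathbf 1(c)$. Here $\mathbf 1$ is the characteristic function of $\prod_{v\in S}\cO_v^\times$.
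\item For every $L$ of type $\Lambda$ and all $c\in F_S^\times$, we have $\int L(b(c)u(y)v_S)\,dy=\int L(b(c)x_{43}(y)v'_S)\,dy$.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{arch}
The integral $I_\infty(w)=\iint\Lambda_\infty(b(c)x_{43}(y)v_\infty)|c|^{w-5/2}\,dy\,d^\times c$ converges for $\mathrm{Re}(w)>0$. There is a vector $v_\infty$, finite under the maximal compact subgroup, with $I_\infty(1/3)\neq0$.
\end{proposition}

We fix such a $v_\infty$.

\begin{corollary}\label{factor}
There is a constant $C_5$ such that, for the data of Proposition \ref{ram} and $\phi=v_\infty\otimes v'_S\otimes v^\circ$,
\[\zeta^S(2)\,\zeta^S(6w)\,I_\infty(w)\,\mathcal D_m(w+\tfrac13,\xi)^2=C_5\,I_m(\phi,w).\]
\end{corollary}
\begin{proof}
Let $v=v_S\otimes v^\circ$ and $v'=v_S'\otimes v^\circ$. Let $c\in\A_f^\times$ have $k_p=\ord_p(c)\in\{0,1,2\}$ for all $p\notin S$. We apply Proposition \ref{descend} to $b(c)v$, using the local results one place at a time.

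By Theorem \ref{unram}(1) and Proposition \ref{ram}(2),
\[Z(f_{b(c)v},w)=W_f(v_0)\,\gamma(c)|c|^{5/6}(\chi_m\mathbf 1)(c_S)\,\zeta^S(6w)\,Z\Big(\beta\otimes\bigotimes_{p\notin S}f_{k_p},\,w\Big).\]
The table (\ref{table}) below shows that $f_0=\kappa_p$. So we may apply Proposition \ref{cubic}(2), with $S$ enlarged by the places where $k_p\ne0$. The residue of the last factor is then $C_2P(c)$, where
\[P(c)=(\ell\otimes\ell)\Big(\xi\otimes\xi\otimes\bigotimes_{p\notin S}B_p(f_{k_p})\Big).\]
On the other side, Theorem \ref{unram}(2) and Proposition \ref{ram}(3) give
\[\int\Lambda_f(u(y)b(c)v)\,dy=|c|^{-1}\int\Lambda_f(b(c)u(y)v)\,dy=|c|^{-1}\int\Lambda_f(b(c)x_{43}(y)v')\,dy.\]
With $C_5=C_3/(C_2W_f(v_0))$ we conclude that
\[C_5\,\gamma(c)^{-1}|c|^{-5/2}\int\Lambda_f(b(c)x_{43}(y)v')\,dy=\zeta^S(2)\,|c|^{-2/3}(\chi_m\mathbf 1)(c_S)P(c).\]
By Theorem \ref{unram}(2), the left side is periodic modulo $6$ in each $k_p\ge0$ and vanishes in the remaining cases. Multiply by $\chi_m(c)|c|^w$ and integrate over $\A_f^\times$. The periodicity yields $\zeta^S(6w)$, and (\ref{square}) with $X=\chi_m(\varpi)q^{2/3-w}$ yields the square of (\ref{Lxi}).
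\end{proof}

\subsection{Algebraicity}
\begin{theorem}\label{main}
There is a constant $\Omega\neq0$, and for each $m\in F^\times/F^{\times2}$ there is a number $x_m$ with $x_m^4\in\Qr$, such that
\[\Res_{s=2/3}D(s,\Psi)\in\Omega\,x_m\,\Qr\]
for every $S$ and every $\Qr$-valued $\Psi$ of class $m$. Consequently the residue of $D(s,\Psi)$ lies in $\Omega\,\ol\Q$ for every $\Psi$ with algebraic values. Likewise, up to a single constant, $W_f$ takes algebraic values on all rational sextic theta vectors.
\end{theorem}
\begin{proof}
The residues in question span $\ol{V_m}$, so we may assume $V_m\neq0$. Let $\rho\in V_m$ be the nonzero residue given by Proposition \ref{ram}(1). Proposition \ref{cubic}(1) shows that
\[V_m=\rho\,\Qr,\qquad\rho\,\ol\rho\in C_1\Qr.\]
Compare the double poles in Corollary \ref{factor}, using Proposition \ref{exterior}. Since $I_\infty(1/3)\neq0$ and $\zeta^S(2)\in\zeta_F(2)\Q^\times$, we obtain
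\[\rho^2\in C_6\,\ol{V_m}{}^2=C_6\,\ol\rho^{\,2}\,\Qr\]
for a constant $C_6$, which must be nonzero. Hence $\rho^4\in C_1^2C_6\Qr$. Let $\Omega$ be a fourth root of the complex conjugate of $C_1^2C_6$, and put $x_m=\ol\rho/\Omega$. The remaining statements follow by decomposing into classes and applying Lemma \ref{sextic}.
\end{proof}

\section{Unramified calculation}\label{sec:unram}
Here we prove Theorem \ref{unram}. Fix $p\notin S$, and abbreviate $G_j=G_j(\varpi)$, $g=g(\varpi)$ and $\gamma=\gamma(\varpi)$.

The following lemma is a form of the Hecke relations of \cite[\S I.4]{kp}. We include a proof because the signs matter: we do not assume that $-1$ is a square. Let $A$ be a set of simple roots $\alpha_i$. Let $L$ be a functional on $\Theta_p^{(n)}$ that is equivariant for the upper unipotent subgroup, with character $\psi$ on the roots in $A$ and trivial character on the other simple roots. Call a torus element $t$ \emph{$A$-dominant} if $\alpha(t)\in\cO_p$ for all $\alpha\in A$. For other $t$ we have $L(tv^\circ)=0$.

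\begin{lemma}\label{hecke}
The function $\delta_n(t)^{-1}L(tv^\circ)$ on $A$-dominant elements extends to a $T^n$-invariant function $\tilde L$ on the cover of the torus. For $\lambda\in(\Z/n)^{n-1}$ put $\varphi(\lambda)=\tilde L(t(\varpi^{\lambda_1},\dots,\varpi^{\lambda_{n-1}}))$. Let $\alpha_i\in A$, and let $l\equiv\lambda_i-\lambda_{i+1}+1\pmod n$ with $0\le l<n$. If $l=0$ then $\varphi(\lambda)=0$. Otherwise
\begin{equation}\label{move}\varphi(\lambda)=q^{1/2-l/n}\,\{\varpi,\varpi\}^{l(\lambda_i+1)}\,G_{6l/n}\,\varphi(\dots,\lambda_{i+1}-1,\lambda_i+1,\dots).\end{equation}
\end{lemma}
\begin{proof}
The Iwahori-fixed vectors of $\Theta_p$ map isomorphically onto the vectors of the Jacquet module fixed by the integral torus. By (T1) they form the line $\C v^\circ$. So for $z\in T^n$, the Iwahori average of $zv^\circ$ is $\mu(z)v^\circ$ for a scalar $\mu(z)$. By the Iwahori factorization, for $A$-dominant $t$ the number $\mu(z)L(tv^\circ)$ is the average of $L(t\ol nzv^\circ)$ over lower unipotent $\ol n\equiv1\pmod\varpi$. If $z$ is dominant, this average is $L(tzv^\circ)$, and projecting to the Jacquet module gives $\mu(z)=\delta_n(z)$. This proves the first statement.

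Now let $\alpha_i(z)=\varpi^{-n}$, and let the other simple roots have large order on $z$. Write $h=h_{i,i+1}$ and $k=\ord\alpha_i(t)$. Only the root $-\alpha_i$ matters in the average, and we find
\[\mu(z)L(tv^\circ)=q^{1-n}L(tzv^\circ)+q\sum_{j=1}^{n-1}\int_{\ord y=j}\psi(\alpha_i(t)/y)\,L\big(tz\,h(-\varpi^n/y)v^\circ\big)\,dy.\]
When $y$ is multiplied by a unit, the last factor changes by a nontrivial tame character. So the $j$th integral vanishes unless $j=k+1$.

We may assume $\tilde L\neq0$. Taking $t$ very dominant then gives $\mu(z)=q^{1-n}\delta_n(z)$. If $0\le k\le n-1$, we have $L(tzv^\circ)=0$. For $k=n-1$ this gives $\tilde L(t)=0$. For $k=l-1\le n-2$ and $\alpha_i(t)=\varpi^k$, the substitution $y=-\varpi^l/y'$ with $y'$ a unit gives
\[\tilde L(t)=q^{1/2-l/n}\{\varpi,-1\}^l\,G_{6l/n}\,\tilde L(t\,h(\varpi^{-l})).\]
Now (\ref{move}) follows from (\ref{th}).
\end{proof}

For $n=3$ and a Whittaker functional, the lemma gives $\varphi(1,0)=q^{-1/6}g\,\varphi(0,0)$ and $\varphi(2,0)=0$. This is the known formula
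\begin{equation}\label{tau}L(a(d)v^\circ)=L(v^\circ)\,|d|^{1/3}\sum_{i\ge0}|d\varpi^{-3i}|^{1/6}g(d\varpi^{-3i}).\end{equation}

\begin{proof}[Proof of Theorem \ref{unram}(1)]
We need $\varphi(j,k,k,0,0)$ for $0\le j\le5$ and $0\le k\le2$. The move (\ref{move}) transposes two adjacent members of the sequence $\lambda_i-i$. Hence $\varphi(\lambda)=0$ unless these are distinct modulo $6$. This leaves
\[(j,k)=(0,0),\ (1,0),\ (1,1),\ (4,1),\ (4,2),\ (5,2).\]
Applying (\ref{move}) successively at the indicated positions $i$ gives
\[\begin{array}{lll}
\varphi(1,0,0,0,0)=q^{-1/3}\epsilon\gamma\,\ol{G_1}\;\varphi(5,5,5,5,5),&i=1,2,3,4,&l=2,3,4,5;\\[2pt]
\varphi(4,1,1,0,0)=q^{-1/2}\epsilon g\,\ol{G_1}\;\varphi(0,0,0,0,0),&i=1,2,&l=4,5;\\[2pt]
\varphi(j,2,2,0,0)=q^{-2/3}\gamma g^2\,\ol{G_1}\;\varphi(j,4,4,4,4),&i=3,4,2,3,&l=3,4,4,5;\\[2pt]
\varphi(5,2,2,0,0)=q^{-1/2}g\,\ol{G_1}\;\varphi(1,1,1,0,0),&i=1,2,&l=4,5.
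\end{array}\]
The central character gives $\varphi(5,5,5,5,5)=\gamma L(v^\circ)$, $\varphi(4,4,4,4,4)=L(v^\circ)$ and $\varphi(5,4,4,4,4)=\varphi(1,0,0,0,0)$.

Now substitute $\ol{G_1}=\gamma^{-1}\cub{2,\varpi}^{-1}g^2$ from (\ref{HD}), and note that $\delta_6(e_1(d)b(c))=|d|^{5/3}|c|^{5/6}$. We obtain the formula of the theorem at $d=\varpi^j$ and $c=\varpi^k$, where the only nonzero values of $f_k(\varpi^j)$ are
\begin{equation}\label{table}
\begin{array}{c|cccccc}
(j,k)&(0,0)&(1,0)&(1,1)&(4,1)&(4,2)&(5,2)\\ \hline
f_k(\varpi^j)&1&q^{-1/3}g^2&q^{-1/2}g^3&q^{-1/2}g^3&q^{-2/3}g^4&q^{-1}g^6
\end{array}
\end{equation}
In each case $j\ge k$, so the torus element is dominant.

For a unit $y$ we have $b(cy)=(c,y)^3b(c)b(y)$ and $e_1(dy)b(c)=(y,dc^2)e_1(d)b(c)e_1(y)$. Since $\gamma(xy)=(x,y)^3\gamma(x)$, the formula extends to all $d$ and $c$ if we put
\[f_k(\varpi^jy)=\cub{y,\varpi}^{2j+k}f_k(\varpi^j).\]
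In particular $f_0=\kappa_p$.

It remains to prove (\ref{square}). We have $\sigma(\varpi^jy)=\cub{y,\varpi}^{-j}\sigma(y)\sigma(\varpi^j)$ and $\sigma(y)\xi_i=\cub{y,\varpi}^{2i}\xi_i$. The integral over $y$ in $B_p(f_k)$ therefore keeps exactly the terms $\xi_i\otimes\xi_{i'}$ with $i+i'\equiv k\pmod3$. By (\ref{omega}), $\sigma(\varpi^j)\omega_p=\xi_j+q^{-1/6}\ol g\,\xi_{j-1}$. Including the weight $|d|^{1/3}=q^{-j/3}$, we get
\begin{align*}
(1+q^{-1})B_p(f_0)&=\big(1+q^{-2/3}g^2\cdot q^{-1/3}\ol g^{\,2}\big)\,\xi_0\otimes\xi_0,\\
(1+q^{-1})B_p(f_1)&=(q^{-1/3}+q^{-4/3})\,q^{-1/2}g^3\cdot q^{-1/6}\ol g\,(\xi_0\otimes\xi_1+\xi_1\otimes\xi_0),\\
(1+q^{-1})B_p(f_2)&=\big(q^{-2}g^4+q^{-8/3}g^6\cdot q^{-1/3}\ol g^{\,2}\big)\,\xi_1\otimes\xi_1.
\end{align*}
After division by $1+q^{-1}$ the three coefficients are $1$, $q^{-1}g^2$ and $q^{-2}g^4$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{unram}(2)]
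Conjugate by an integral Weyl element taking the ordering $(2,3,4,5,1)$ to the standard one. Then Lemma \ref{hecke} applies with $A=\{\alpha_1,\alpha_2,\alpha_3\}$, and $b(c)$ becomes a lift of $\diag(c,c,1,1,1)$, on which $\delta_6=|c|^{5/2}$. This gives the periodicity. It also gives the vanishing, since $k-1,k-2,-3,-4$ are distinct modulo $6$ only for $k\equiv0,1,2$.

Next,
\begin{equation}\label{x24}L(b(c)x_{43}(y)x_{24}(r)v)=\psi(-ry)\,L(b(c)x_{43}(y)v)\end{equation}
for any vector $v$. For $v=v^\circ$ this forces $y\in\cO_p$, which evaluates the first integral.

For the second, let $0\le k\le2$ and suppose $L(b(c)u(y)v^\circ)\neq0$. Invariance of $v^\circ$ under $x_{21}(r)$ for $r\in\cO_p$ gives $\psi(ry_3)=1$. So $y_3\in\cO_p$, and the factor $x_{13}(y_3)$ may be dropped. Invariance under $x_{31}(r)$ then gives $cy_4\in\cO_p$. It follows that $x_{14}(y_4)v^\circ$ is fixed by $x_{41}(\varpi^4\cO_p)$, and this gives $\varpi^4y_5\in\cO_p$. The integrand is thus supported on $\max|y_j|\le q^4$.

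Let $1\le i\le4$, and work in the Jacquet module along $\ol U$. The integral of $u(y)v^\circ$ over the shell $\max|y_j|=q^i$ is fixed by $e_1(\cO_p^\times)$, which merely rescales $y$. By the Iwasawa decomposition, each $u(y)v^\circ$ on this shell has the same image as $tv^\circ$, for some $t$ in the cover of $\GL_1\times\GL_4$ with unit determinant and with first entry of order $-i$. On this vector $e_1(r)$, for $r\in\cO_p^\times$, acts by the nontrivial character $(\varpi,r)^i$. So the shell contributes zero. Only $y\in\cO_p^3$ remains.
\end{proof}

\section{Ramified calculation}\label{sec:ram}
We now prove Propositions \ref{ram} and \ref{arch}. No explicit knowledge of the Whittaker models at the places above $6$ is needed.

\begin{lemma}\label{kirillov}
Fix a maximal unipotent subgroup and a character of it that equals $\psi$ on a simple root $\alpha$. Let $t(c)$, for $c\in F_S^\times$, be a continuous lift of a cocharacter with $\alpha(t(c))=c$. For every locally constant, compactly supported map $c\mapsto v(c)\in\Theta_S$, there is $v\in\Theta_S$ with $t(c)v\equiv v(c)$ in the twisted Jacquet module for all $c$. If the $v(c)$ are rational, then $v$ may be taken rational. The same holds with several roots and variables.
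\end{lemma}
\begin{proof}
Let $\beta$ be the characteristic function of a small neighborhood of $c_0$, and write $\beta(c)=\int\hat\beta(r)\psi(cr)\,dr$. Put
\begin{equation}\label{conv}v=\int\hat\beta(r)\,x_\alpha(r)\,t(c_0)^{-1}v(c_0)\,dr.\end{equation}
Then $t(c)v\equiv\beta(c)v(c_0)$. The integral is a finite sum with coefficients in $\Qr$. The general case is a finite sum of such vectors, and for several roots one convolves along each.
\end{proof}

\begin{proof}[Proof of Proposition \ref{ram}]
Choose $S$ and $\Psi$ such that $D_m(s,\Psi)$ has a pole at $2/3$. For $y\in\cO_S^\times$, reciprocity gives $g(yc)^2=\cub{y,c}_S\,g(c)^2$. Averaging over $y$, we may assume that $\Psi(yc)=\cub{y,c}_S^{-1}\Psi(c)$. Since $\A_f^\times=F^\times F_S^\times\prod_{p\notin S}\cO_p^\times$, the functions with this property are exactly those appearing in (\ref{Lxi}). So $\xi\mapsto\Res\mathcal D_m(s,\xi)$ is a nonzero linear form on $\Sigma_S$.

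The Jacquet integral identifies the twisted Jacquet module of the principal series with $\Sigma_S$ \cite[\S I.3]{kp}, and the twisted Jacquet functor is exact. Since $W_f(v_0)\ne0$, it follows that $\omega_S\neq0$. As $\Sigma_S$ is irreducible, the linear form is nonzero at $\xi=\sigma(d_0)\omega_S$ for some $d_0$. Its value lies in $V_m$, because the Jacquet integral of $v_0$ is a finite sum. We take for $\beta$ a $\Qr$-multiple of the characteristic function of a small neighborhood of $d_0$. This proves (1).

Lemma \ref{kirillov}, applied to the roots $\alpha_1$ and $\alpha_3$, gives a rational $v_S$ satisfying (2). It is a sum of convolutions along $x_{34}$ as in (\ref{conv}).

For $L$ of type $\Lambda$, the functional $v\mapsto\int L(u(y)v)\,dy$ transforms by $\psi$ under $x_{34}$, since $x_{34}$ normalizes the group of the $u(y)$. Hence $\int L(b(c)u(y)v_S)\,dy$ vanishes for $c$ outside a compact set that is independent of $L$. For $c$ in this set, the argument with $x_{21},x_{31},x_{41}$ from Section \ref{sec:unram} confines $y$ to a fixed compact set. The integral is therefore $L(v(c))$, for a locally constant, compactly supported family of rational vectors $v(c)$ independent of $L$.

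By Lemma \ref{kirillov} it equals $L(b(c)v_1)$ for some rational $v_1$. Finally, convolve $v_1$ along $x_{24}$ with the characteristic function of a large lattice. By (\ref{x24}), this cuts off the integral over $x_{43}(y)$ to a small subgroup that fixes $v_1$. A rational multiple of the resulting vector satisfies (3).
\end{proof}

\begin{proof}[Proof of Proposition \ref{arch}]
We may work at one complex place, where the cover splits. The functional $\Lambda_\infty$ factors through a principal series of $\GL_1\times\GL_4$. Its leading exponent is the character $\delta_6'$ obtained from $\delta_6$ by ordering the coordinates as $(2,3,4,5,1)$. The estimates of \cite[\S15.2]{wal} give, for all $\varepsilon,R>0$ and for $k$ in the maximal compact subgroup,
\[|\Lambda_\infty(tkv)|\le\|v\|\,\delta_6'(t)\prod_{i=2}^4|\alpha_i(t)|^{-\varepsilon}(1+|\alpha_i(t)|)^{-R},\]
where $\|\cdot\|$ is a continuous seminorm. For $|y|\geq1$, the torus part of $b(c)x_{43}(y)$ has $(|\alpha_2|,|\alpha_3|,|\alpha_4|)\asymp(|y|,|c/y^2|,|y|)$. Also $\delta_6'(b(c))=|c|^{5/2}$. So the integral converges for $\mathrm{Re}(w)>0$ and is continuous in $v_\infty$.

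Start with a vector on which $\Lambda_\infty$ is nonzero. Convolving along $x_{24}$ localizes the integrand near $y=0$, by (\ref{x24}), so we can make the integral over $y$ nonzero at $c=1$. To localize in $c$, we convolve along $x_{25}$ after noting that the functional $v\mapsto\int\Lambda_\infty(b(c)x_{43}(y)v)\,dy$ may be replaced by $v\mapsto\Lambda_\infty(b(c)v)$, as follows. If $v$ is the convolution of $v_1$ along $x_{24}$ with a Schwartz function, then (\ref{x24}) shows that the integral over $y$ equals $\Lambda_\infty(b(c)v_2)$, where $v_2$ is the convolution of $v_1$ along $x_{43}$ with the Fourier transform of that function. Such vectors $v_2$ are dense. It therefore suffices to know that the continuous functional
\[v_2\mapsto\int\Lambda_\infty(b(c)v_2)|c|^{1/3-5/2}\,d^\times c\]
is nonzero, and this follows by convolving along $x_{34}$ as in (\ref{conv}). The vectors that are finite under the maximal compact subgroup are dense, so the proposition follows.
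\end{proof}

\section{The classical coefficients}\label{sec:classical}
For nonzero $r,c\in\cO_S$, the sextic Gauss sum is
\[g_6(r,c)=\sum_{y\in(\cO_S/c)^\times}\ \prod_{p\mid c}(c,y)_p\,\psi_p(ry/c).\]
For suitable choices of $\psi$ and of the embedding of $\mu_6$, this is the sum used in \cite{bh}.

\begin{corollary}\label{classical}
For every $S$, every nonzero $r\in\cO_S$ and every $\Psi:F_S^\times/F_S^{\times6}\to\ol\Q$, the residue at $s=2/3$ of
\[\sum_{c\in\cO_S/\cO_S^{\times6}}g_6(r,c)\Psi(c)Nc^{-s-1/2}\]
lies in $\Omega\,\ol\Q$. In particular, over $\Q(\sqrt{-3})$ the ratio of any two nonzero coefficients $\tau(r,V)$ of \cite[\S2.2]{bh} is algebraic.
\end{corollary}
\begin{proof}
Let $S'$ consist of $S$ and the primes dividing $r$. The Gauss sum is a product of local factors. At $p\notin S'$ the factor is $|c|_p^{-1/2}(r,c)_pG_1(c)$, and by reciprocity the product of these symbols is a function of $c$ in $F_{S'}^\times/F_{S'}^{\times6}$. At $p\in S'\setminus S$ the factor vanishes if $\ord_p(c)>\ord_p(r)+1$. Otherwise it is algebraic, and it depends only on $\ord_p(c)$ and on the class of $c$ modulo sixth powers.

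Sorting the terms by their orders at the places of $S'\setminus S$ expresses the series as a finite sum of terms $k^{-s}D(s,\Psi')$ formed with $S'$. Here each $k$ is a positive integer and each $\Psi'$ has algebraic values, so Theorem \ref{main} applies. Finally, $\tau(r,V)$ is by definition a residue of this kind, with $\Psi$ a characteristic function, multiplied by $N_{F/\Q}(r)^{1/12}\zeta^S(2)$.
\end{proof}

\appendix
\section{Regularized Rankin-Selberg integrals}\label{app}
We recall the formula of Zagier \cite{zag}. Its proof uses only reduction theory and the constant term of an Eisenstein series of rank one, so it applies when $G$ is $\PGL_2$ or a cubic cover of $\SL_2$ over a number field. Let $\Phi$ be a function of uniform moderate growth on $G(F)\backslash G(\A)$ with constant term $\Phi^0+\Phi^1$. Suppose that $\Phi^0$ is homogeneous of degree $2/3$ in the height and that $\Phi^1$ decreases rapidly in the cusp. Let $\Phi^Y$ be obtained from $\Phi$ by subtracting $\Phi^0$ above a large height $Y$. For a standard section $f_s$ of degree $s$,
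\begin{equation}\label{zag}\int_{T(F)N(\A)\backslash G(\A)}\Phi^1f_s=\int_{G(F)\backslash G(\A)}\Phi^YE(f_s)-[\Phi^0,f_s]\frac{Y^{s-1/3}}{s-1/3}+[\Phi^0,M(s)f_s]\frac{Y^{2/3-s}}{s-2/3}.\end{equation}
Here $TN$ is the Borel subgroup, $M(s)$ is the global intertwining operator, and $[\,\cdot\,,\cdot\,]$ is the integral of the product over the elements of height one. The integral on the right has poles only where $E(f_s)$ does.

\begin{proof}[Proof of Proposition \ref{zagier}]
Put $s=w+1/3$. The function $k\mapsto\int\Phi^1(h(x^3)k)|x|^{6w-4}\,d^\times x$ on the cover of $\SL_2(\A)$ is a section of degree $1-s$, and it lies in finitely many types of the maximal compact subgroup. So its value at $1$ is the left side of (\ref{zag}), for a standard section $f_s$ that represents evaluation at $1$ on these types.

The Eisenstein series has at most a simple pole at $s=2/3$. The coefficient of $(s-2/3)^{-2}$ in (\ref{zag}) is therefore $[\Phi^0,\Res M(s)f_s]$. By adjointness this is a nonzero constant times $(\Res M(s)\Phi^0)(1)$. On spherical vectors the finite part of $M(s)$ acts by $\zeta_F(6s-3)/\zeta_F(6s-2)$, so $\Res M(s)$ is a nonzero constant times $M^*$.

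This treats the integral of $\Phi^1([x])|x|^{3w-2}$ over squares $x$. Up to a factor $2$, the full integral is the average of such integrals for the right translates of $\Phi$ by finitely many $[x_j]$, with weights $|x_j|^{3w-2}$. The $x_j$ represent the idele classes modulo squares and a small open compact subgroup of $\A_f^\times$. Since $(M^*\Phi^0_\chi)([x])=\chi(x)|x|(M^*\Phi^0_\chi)(1)$, only $\chi=1$ survives the average.
\end{proof}

\begin{proof}[Proof of Proposition \ref{norm}]
The argument follows \cite[\S II.2]{kp}. Write $\approx$ for equality up to a factor in $(\Qr)^\times$ and a fixed nonzero factor for each infinite place of $E$. Let $r_E$ be the residue of $\zeta_E$ at $1$. With our measures, $E^\times\backslash\A_E^1$ has volume $\approx r_E$.

By Lemma \ref{kirillov} we may change $v$, without changing $W_f(v)$, so that its Whittaker function on $a(E_S^\times)$ is $W_f(v)$ times the characteristic function of the units. Let $\theta$ be the corresponding theta function. Apply (\ref{zag}) to $\Phi=|\theta|^2$ on $\PGL_2$, with $f_s$ representing evaluation at $1$. By (\ref{tau}) the left side is
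\[\int_{\A_E^\times}|W(a(y)\theta)|^2|y|^{s-1}\,d^\times y=|W_f(v)|^2\,Z_\infty(s)\,\frac{\zeta_E^S(3s-1)\zeta_E^S(s)}{\zeta_E^S(2s)},\]
where $Z_\infty(1)\approx1$. Its residue at $s=1$ is $\approx r_E|W_f(v)|^2$. The residue of the right side of (\ref{zag}) is $\|\theta\|^2\Res_{s=1}E(f_s)\approx\|\theta\|^2r_E/\zeta_E(2)$.

It remains to compute $\|\theta\|^2$. The residue of the cubic intertwining operator is $\approx r_E/\zeta_E(2)$ times the normalized operator, which is defined over $\Qr$. So $\theta$ is the residue of the Eisenstein series attached to a section $f$ that is $\approx\zeta_E(2)/r_E$ times a rational one. Langlands' inner product formula for residues gives $\|\theta\|^2\approx[\theta_N,\ol f]$, where $\theta_N$ is the constant term. This pairing is the volume of $E^\times\backslash\A_E^1$ times a finite average. Hence $\|\theta\|^2\approx\zeta_E(2)$ unless $\theta=0$, and the proposition follows.
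\end{proof}

\end{document}
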